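\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\br}[1]{\overline{#1}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{Stable lattices in semi-stable representations of arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $p\ge5$. We compute the semi-simplified reduction of the semi-stable representation $V_{k,\cL}$ for every weight $k\ge 3$ and every $\cL$. When it is reducible and not a twist of $1\oplus\omega$, we prove that the reducibility ideal of $V_{k,\cL}$ is generated by $p\,i(k-1-i)$, for an integer $i$ attached to $\cL$. If the reduction is not scalar, this gives all the stable lattices and their reductions. The proof applies the maximum principle to a family of hypergeometric Frobenius matrices.
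\end{abstract}

\section{Introduction}

Fix a prime $p\ge5$ and a square root of $p$. For $k\ge3$ and $\cL\in\br\Q_p$, let $V_{k,\cL}$ be the irreducible semi-stable representation of $G_{\Q_p}$ with Hodge--Tate weights $(0,k-1)$ and $\cL$-invariant $\cL$. Chitrao and Ghate \cite{CG23} found its semi-simplified reduction $\br V_{k,\cL}$ for $k\le p+1$. Our goal is to describe the stable lattices themselves, with no bound on $k$. This requires computing $\br V_{k,\cL}$ in all weights as well.

The classes of stable $\br\Z_p$-lattices in an irreducible two-dimensional representation are the points of the Bruhat--Tits tree within some distance $\delta$ of a segment of some length $\ell$ \cite{BC}. Distances are measured by the valuation $v$ with $v(p)=1$, and $\delta=0$ unless the reduction is scalar. We call $\ell+4\delta$ the \emph{depth}. It is the valuation of the reducibility ideal, generated by the $\det(xy-yx)$ for $x,y$ in the image of $\br\Z_p[G_{\Q_p}]$.

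Put $r=k-2$. Call $d$ \emph{admissible} if $0\le d\le\min(r-1,p-1)$ and $d\equiv r-1\bmod 2$. For $s\in\Z$, let $d_s=d$ or $p-1-d$ according as $s$ is even or odd, and put
\[
n_s=\tfrac12\big(r-1-d_s-(p+1)s\big),\qquad i_s=n_s+s+1,\qquad \Sigma=\{s:n_s\ge0\}.
\]
Let $M$ be the number of non-negative elements of $\Sigma$. Write $(x)_j=\Gamma(x+j)/\Gamma(x)$ and $H_j=1+\frac12+\dots+\frac1j$. With two variables $q,\theta$, define
\begin{equation}\label{alpha}
\begin{aligned}
\alpha_s&=q^{i_s}\,n_s!\,(-r-(p+1)\theta)_{n_s}(1+\theta)_s(1+p\theta)_{ps+d_s},\\
\eta&=r!\,p^{-1/2}q^{(r+1)/2}\big(\theta^{-1}+\tfrac{p-1}2\cL+(p+1)H_r\big).
\end{aligned}
\end{equation}
Let $[s,s']$ be $1/(s'-s)$ if $s\equiv s'\bmod 2$, and $2\theta+s+s'+1$ otherwise. For finite $S\subset\Sigma$ put
\begin{equation}\label{CS}
C_S=\prod_{s\in S}\Big(\frac{\alpha_s}{\eta}\prod_{s'\in\Sigma\setminus S,\ s'>s}[s,s']^2\Big).
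\end{equation}
Say that $S$ has \emph{level} $m\le1+\max\Sigma$ if it has as many even elements, and as many odd elements, as $\Sigma\cap[m,\infty)$. Let $\tau_\od$ and $\tau_\ev$ be the sums of the $C_S$ of odd and of even level. We shall see that
\[
Q_\od=\lim_{\theta\to0}\theta^{-M}\tau_\od,\qquad Q_\ev=\lim_{\theta\to0}\theta^{-M}\tau_\ev
\]
are polynomials in $\cL$ whose coefficients converge for $0<|q|\le|p|$. At $q=p$ their ratio
\[
\Lambda_d=Q_\od/Q_\ev
\]
is a rational function of $\cL$ of degree $M$. Let $\Omega_d$ be the locus $v(\Lambda_d)=0$, except that $\Omega_0$ is the locus $v(\Lambda_0)\ge0$ and $\Omega_{p-1}$ is the locus $v(\Lambda_{p-1})\le0$.

Let $\cL\in\Omega_d$. The polynomial $Q_\od-\Lambda_d(\cL)Q_\ev$ has one Puiseux root $\cL_s(q)$ for each $s\ge0$ in $\Sigma$, with a pole of order $\frac{r+1}2-i_s$ at $q=0$. Factor this polynomial over the meromorphic functions on $|q|\le|p|$. We call $i_s$ an \emph{index} of $\cL$ if the irreducible factor with root $\cL_s(q)$ vanishes at $(p,\cL)$.\footnote{Two conventions are needed. Put $\lambda=\Lambda_d(\cL)$ for $d\le1$ and $\lambda=\Lambda_d(\cL)^{-1}$ for $d\ge p-2$. If $d=1$ or $p-2$, delete the open disc $|q-p\lambda^2|<|p|$. If $\lambda=0$, replace it by $1-q/p$.}

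\begin{theorem}\label{main}
Let $p\ge5$, $k\ge3$ and $\cL\in\br\Q_p$.
\begin{enumerate}
\item We have
\[
\br V_{k,\cL}\sim\begin{cases}
\mu_{\bar\lambda}\,\omega^{(r+1+d)/2}\oplus\mu_{\bar\lambda^{-1}}\omega^{(r+1-d)/2},&\text{if }\cL\in\Omega_d,\\
\ind(\omega_2^{d})\otimes\omega^{(r+1-d)/2},&\text{if $\cL$ lies in none of these loci.}
\end{cases}
\]
In the first case $\bar\lambda\equiv\Lambda_d$ if $0<d<p-1$, while $\bar\lambda+\bar\lambda^{-1}\equiv\Lambda_0$ or $\Lambda_{p-1}^{-1}$ if $d=0$ or $p-1$. In the second case $d$ is the least admissible integer with $v(\Lambda_d)>0$, or the largest admissible integer plus $2$ if there is none.
\item Suppose that $\cL\in\Omega_d$ and that $\br V_{k,\cL}$ is not a twist of $1\oplus\omega$. Then, for any index $i$ of $\cL$, the depth of $V_{k,\cL}$ is
\[
1+v\big(i(k-1-i)\big).
\]
If $\br V_{k,\cL}$ is not scalar, the stable lattices form a segment of this length. Its ends reduce to the two non-split extensions, and all other stable lattices have split reduction.
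\item If $\br V_{k,\cL}$ is scalar, then $\min(2\delta,\frac12)=\min\big(v(\Lambda_d^{\pm2}-4),\frac12\big)$, with sign $+$ for $d=0$ and $-$ for $d=p-1$. This determines $\ell$ and $\delta$ when $p\nmid i(k-1-i)$.
\end{enumerate}
\end{theorem}

We make some comments.
\begin{enumerate}
\item For $k\le p+1$ we have $M=1$ and $i=(r+1-d)/2$. The term of $\Lambda_d$ of lowest order in $q$ contributes $(-1)^i(1-p)\,i\binom{r+1-i}{i}p^{r/2-i}\cL$, in agreement with the constants of \cite{CG23}. The shift by harmonic sums appears in Proposition~\ref{limit}. In this range the depth in (2) is always $1$.
\item For larger weights, Bergdall--Levin--Liu \cite{BLL} and Chitrao--Ghate \cite{CG26} treat sufficiently negative $v(\cL)$. An \cite{An} obtains the sufficiently negative values of $v(\cL)$ attached to generic reducible residual representations from the ghost theorem of \cite{LTXZ}.
\item Lattices were studied for $k<p$, using strongly divisible modules, by Breuil--M\'ezard \cite{BM}, Guerberoff--Park \cite{GP} and Lee--Park \cite{LP}. Parts (2) and (3) hold in every weight. They imply that the $M$ points of a fibre of $\Lambda_d$ covered by (2) have depths $1+v(i_s(k-1-i_s))$, one for each $s\geq 0$ in $\Sigma$. In particular the depth is unbounded as $k$ varies.
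\item The theorem is not a complete classification. We do not determine the lattices when $\br V_{k,\cL}$ is a twist of $1\oplus\omega$. For scalar reductions with $p\mid i(k-1-i)$, we determine $\ell+4\delta$ but not always $\delta$.
\end{enumerate}

\section{Notation}
\begin{itemize}
\item $\omega,\omega_2$ are the fundamental characters, $\ind(\omega_2^c)$ has determinant $\omega^c$, and $\mu_x$ is the unramified character taking geometric Frobenius to $x$.
\item $G_\infty$ is the absolute Galois group of $\Q_p((-p)^{1/p^\infty})$.
\item $w$ is a variable, $\varphi(w)=w^p$, $u=w^{p-1}$, $z=-u/q$ and $\zeta=w/(-q)^{1/(p-1)}$. Series in $q$ may involve a fixed root of $q$.
\item \emph{Radius} $R$ means the circle $v(u)=Rv(q)$, and $v_R$ is its Gauss valuation.
\item $e_+(x)$ and $e_-(x)$ are the upper and lower unipotent $2\times2$ matrices.
\item \emph{Small} means of positive valuation, and $\equiv$ means equality up to small terms.
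\item $F(a,b;c;x)=\sum_j\frac{(a)_j(b)_j}{j!(c)_j}x^j$.
\end{itemize}

\section{Overview}

We work with Frobenius matrices over the Kummer tower, as in \cite{Kis}.
\begin{enumerate}
\item Pad\'e approximants to the logarithm give a Frobenius matrix $A_s$ of $V_{k,\cL}$ for each $s\ge0$ in $\Sigma$. It deforms with three parameters $n,\theta,q$, and has a normal form for $q$ near $0$ (Sections~\ref{s4}, \ref{s5}).
\item Small denominators can destroy convergence at $q=p$. So, for each invariant $f$ of normal forms, we assemble its values for all $s$ into one matrix $f(U)$, where $U$ is a Cauchy matrix (Section~\ref{s6}).
\item The matrix $f(U)$ is bounded at the Gauss point of the $(n,\theta)$-bidisc and has no poles. It is therefore bounded everywhere (Sections~\ref{s7}--\ref{s9}).
\item The invariant measuring depth vanishes on two lines. This gives a divisibility of rows which determines the size of its eigenvalues (Section~\ref{s10}).
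\item A multiplicity count shows that no reducible point was missed (Section~\ref{s11}).
\end{enumerate}
Varying the weight is suggested by \cite{CGY} and by the ghost series of \cite{BP}. The sums $\tau$ are modelled on soliton tau functions and on the series of \cite{GIL}. The approximation argument in Section~\ref{s4} is of the kind used in \cite{Ked}.

\section{Normal forms}\label{s4}

Work over a complete valued field with $v(q)>0$. Let $A,B$ be invertible $2\times2$ matrices of functions on radius $R$. A \emph{morphism} $A\to B$ is a matrix $T$, holomorphic on the radii $[R,pR]$, with $A\varphi(T)=TB$. This equation continues $T$ analytically, so $R$ may move in any interval on which $A$ and $B$ are holomorphic and invertible. On all matrices in $w$ below, $w\mapsto xw$ with $x^{p-1}=1$ acts as conjugation by $\diag(1,x^d)$.

\begin{lemma}\label{nf}
Let $\Phi\in\mathrm{SL}_2$ be constant, with $v(\Phi)\ge-\varepsilon$ and $v_R(A-\Phi)\ge c$. Suppose that $c'=\min(c,Rv(q))>10\varepsilon\ge0$.
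\begin{enumerate}
\item $A$ is isomorphic to a \emph{normal form} $B=\Psi+\sum_{j>0,\,p\nmid j}B_jw^{-j}$, depending analytically on any parameters. It differs from the sum of the terms of $A$ with these exponents by a matrix of valuation at least $c+c'-4\varepsilon$.
\item Morphisms between such normal forms are constant.
\item If $\varepsilon=0$, then $g\Phi g'$ also has a normal form, whenever $g,g'$ are holomorphic and invertible on $[R',R]$, with $R'<R<pR'$, $v_R(g-1)>0$ and $v_{R'}(g'-1)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Seek $T=1+T_++T_-$ and $B=(1+Y)\Phi$, where $T_\pm$ have exponents of sign $\pm$. With $\phi(T)=\Phi\varphi(T)\Phi^{-1}$, the equation is
\[
T_+-\phi(T_-)+Y=(A\Phi^{-1}-1)+\phi(T_+)-T_-+\text{products}.
\]
The three unknowns on the left have complementary sets of exponents. The maps $T_+\mapsto\phi(T_+)$ and $\phi(T_-)\mapsto T_-$ raise $v_R$ by at least $Rv(q)-2\varepsilon$. So the equation is solved by contraction, with the stated estimate.

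(2) In $B\varphi(T)=TB'$ keep the positive exponents and the negative multiples of $p$. The constant term of $T$ does not contribute. If $m=\min(v_R(T_+),v_R(\varphi T_-))$, then $T_+\Psi'-\Psi\varphi(T_-)$ has valuation at most $m+\varepsilon$ and at least $m+c'-\varepsilon$. So $m=\infty$.

(3) By contraction write $g=g_+g_-$ on radius $R$, with $g_\pm\equiv1$ having exponents $\geq0$ and $\le0$. Then $g\Phi g'\cong g_-\Phi g'\varphi(g_+)$, which is $\equiv\Phi$ on radius $R'$.
\end{proof}

An \emph{invariant} is a polynomial in the traces of words in $\Psi$, the $B_j$ and, if $0<d<p-1$, $\diag(1,0)$. We allow powers of $q$ as coefficients. Write $\beta_j,\gamma_j$ for the upper right and lower left entries of $B_j$.

\begin{lemma}\label{closed}
In analytic families $A,B$ with $q\neq0$, the existence of a non-zero morphism $A\to B$ is a Zariski closed condition.
\end{lemma}
\begin{proof}
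Modulo compact operators, $T\mapsto TB-A\varphi(T)$ is $T\mapsto T_{\ge0}B-A\varphi(T_-)$. Hankel operators are compact. So, modulo compact operators, $T$ is recovered from its image $Y$ through $(YB^{-1})_{\ge0}$ and $(A^{-1}Y)_-$. Locally, the kernel is therefore that of a map out of a finite free module.
\end{proof}

Now take $q=p$, coefficients in a finite extension of $\Q_p$, $u=[(-p)^\flat]$ and $i=i_0$. If $B$ is \'etale, let $V(B)$ be the space of rows $\mathbf x$ over the extended Robba ring with $\varphi(\mathbf x)=\mathbf xB$. The group $G_\infty$ acts through $\mathbf x\,\diag(w^i,w^{i+d})$. This is the usual two-dimensional representation attached to an \'etale $\varphi$-module, and it is compatible with reduction. If $B\equiv\Psi$ has residual eigenvalues $\bar\lambda,\bar\lambda^{-1}$, then $V(B)$ reduces to $\mu_{\bar\lambda^{-1}}\omega^i\oplus\mu_{\bar\lambda}\omega^{i+d}$.

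\begin{lemma}\label{tree}
Let $B$ be a normal form with $\Psi$ integrally invertible and all $B_j$ small. Suppose that $V(B)$ extends to $G_{\Q_p}$ and that its reduction is not a twist of $1\oplus\omega$. Then its tree of stable lattices is isometric to that of $\Psi$, the $B_j$ with $j<p$ and, if $0<d<p-1$, $\diag(1,0)$. On each such lattice the $B_j$ with $j>p$ are small.
\end{lemma}
\begin{proof}
A lattice stable under all the coefficients gives a $G_\infty$-stable lattice. On it, $\br B$ is triangular with constant diagonal. If the corner entry has lowest exponent $-j<0$, then $p\nmid j$. By Artin--Schreier theory the extension is then non-split, with ramification break $j$. Otherwise $\br B$ is constant. In both cases the stable lines on the two sides correspond, so the trees agree.

Restriction $H^1(G_{\Q_p},\chi)\to H^1(G_\infty,\chi)$ is injective for $\chi\ne\omega$ \cite[Lemma 5.4.2]{GLS}. So the two groups have the same stable lattices. Abelian extensions of exponent $p$ of $\Q_p^{\rm nr}(\mu_p)$ have breaks at most $p$, and the Herbrand function of the Kummer tower over this field is the identity on $[0,p]$. By \cite{Win}, $j\le p$. Hence omitting the $B_j$ with $j>p$ changes no stable line.
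\end{proof}

\begin{lemma}\label{edge}
Let $1\le d\le p-1$. Suppose that $B$ differs from $\mat\lambda{w^{-d}}0{\lambda^{-1}}$ by a matrix of valuation $\ge c>0$ on all radii in $(0,R]$. If $v(\lambda)>0$ is small enough in terms of $c,R$, then $B$ is \'etale with reduction $\ind(\omega_2^d)\otimes\omega^i$.
\end{lemma}
\begin{proof}
Change basis by $e_-(\lambda^{-1}w^d)$ and then by $\diag(w^{-d/(p+1)},w^{d/(p+1)})$. With $x=u^{d/(p+1)}$, the displayed matrix becomes $\mat{\lambda x^{-1}+\lambda^{-1}x^p}1{-1}0$. On the circle $v(x)=v(\lambda)/2$, its first entry and the error are small. Lemma~\ref{nf}, in the variable $w^{1/(p+1)}$, gives the residual equation $\varphi^2\mathbf x_1=-u^d\mathbf x_1$.
\end{proof}

\section{Hypergeometric matrices}\label{s5}

In this section, we deform a Frobenius matrix of $V_{k,\cL}$. For parameters $n,t,\nu$, put $a=n+\nu+1$, $b=n+t+1$, $N=n+t+\nu+1$, $h=a+b$, and
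\begin{align*}
F_\infty&=\mat{F(-n,-b;\nu+1;z^{-1})}{-\frac a\nu F(-N,1-a;1-\nu;z^{-1})}{\frac b{(\nu+1)z}F(-n,1-b;\nu+2;z^{-1})}{F(-N,-a;-\nu;z^{-1})},\\
F_0&=\mat{F(-N,-b;-t;z)}{\frac{az}{t+1}F(-n,1-a;t+2;z)}{-\frac btF(-N,1-b;1-t;z)}{F(-n,-a;t+1;z)}.
\end{align*}
Suppose for a moment that $n,N\ge0$ are integers and $t\notin\Z$. Consider
\[
z^Z\prod_{j=0}^n(Z-t-1-j)^{-1}\prod_{j=0}^N(Z-j)^{-1}
\]
and its product with $(b-Z)/(Z-t)$. For each function, let $x$ and $-y$ be the sums of the residues on $t+\Z$ and on $\Z$. Expansion at $Z=\infty$ shows that $x-y=O((z-1)^h)$. Evaluating the residues, the matrix $P$ with these two rows $(x,y)$ is
\begin{equation}\label{pade}
P=F_\infty\mat{x_1z^b}00{y_2z^N}=F_0\mat0{y_1}{x_2z^t}0,\qquad
\frac{x_1}{y_1}=(-1)^{n+N}\frac{N!\,\Gamma(-\nu)}{n!\,\Gamma(t+1)},
\end{equation}
for non-zero constants $x_1,x_2,y_1,y_2$. By degrees, $\det P$ is a constant times $z^t(z-1)^h$. So the rows are a basis, over Laurent polynomials, of all such pairs $(x,y)$.

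Now let $n,\theta$ be variables. Put $n_0=n$, $n_{s-1}=n_s+d_s+1$, $t_s=\theta+s$ and $\nu_s=pt_s+d_s$. This defines $a_s,b_s,N_s$, and $h$ does not depend on $s$. At the \emph{base point} $(n,\theta)=(\frac{r-1-d}2,0)$ we have $b_s=i_s$ and $a_s=k-1-i_s$. Let the $\eta_s$ be multiples of one coordinate $\eta$, with
\begin{equation}\label{rho}
\frac{\eta_s}{\eta_{s-1}}=\rho_s:=q^{d_s}\frac{(n_s+1)_{d_s+1}(-N_s)_{d_s+1}}{t_s\,(pt_s-d_s)_{2d_s+1}}.
\end{equation}
For $n=\frac{r-1-d}2$ and $s\in\Sigma$ we take $\eta_s=\eta/\alpha_s$. Let a tilde denote conjugation by $\diag(1,\zeta^{d_s})$. Using the parameters $n_s,t_s,\nu_s$, put
\[
A_s=\tilde F_\infty\,\diag(\eta_s,\eta_s^{-1})\,\varphi(\tilde F_0)^{-1},
\]
and swap the two basis vectors if $s$ is odd. Up to a monomial change of basis, this is
\begin{equation}\label{Au}
u^{b_s-b_0}F_\infty\,\diag(\eta_s,\eta_s^{-1}u^{d_s})\,\varphi(F_0)^{-1}.
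\end{equation}
The swap has the same effect as the substitution $(n,t,d,\eta)\mapsto(N,-1-t,p-1-d,\eta^{-1})$.

\begin{lemma}\label{contig}
The $A_s$ are isomorphic to each other by Laurent polynomial matrices.
\end{lemma}
\begin{proof}
Let a prime denote the shift $(n,t,\nu)\mapsto(n+d+1,t-1,\nu-2d-1)$, with $d=d_s$. In the situation of \eqref{pade}, $T=P'P^{-1}$ is a Laurent polynomial of bounded degree, and
\[
TF_\infty=F'_\infty\diag(c_1z^d,c_2z^{-d-1}),\qquad TF_0=F_0'\diag(c_3,c_4z^{-1}).
\]
Here $c_1c_2=c_3c_4$ and $c_1/c_3=(-1)^dt(\nu-2d)_{2d+1}/\big((n+1)_{d+1}(-N)_{d+1}\big)$. After scaling so that $c_3=1$, the coefficients of $T$ are rational in the parameters. By Zariski density these identities hold in general. Substitute them in \eqref{Au}.
\end{proof}

For integers $t_0,\nu_0\ge0$, put
\[
c_\infty=-\frac{(-a)_{\nu_0+1}(-N)_{\nu_0}}{\nu_0!\,(-\nu)_{\nu_0+1}},\qquad
c_0=-\frac{(-b)_{t_0+1}(-N)_{t_0}}{t_0!\,(-t)_{t_0+1}}.
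\]
These are the coefficients of $z^{-\nu_0}$ in $(F_\infty)_{12}$ and of $z^{t_0}$ in $(F_0)_{21}$. The residue of $F(a,b;c;x)$ at $c=-m$ is a multiple of $x^{m+1}F(a+m+1,b+m+1;m+2;x)$. It follows that
\[
F_\infty^*=F_\infty e_+(-c_\infty z^{-\nu_0}),\qquad F_0^*=F_0e_-(-c_0z^{t_0})
\]
have no pole along $\nu=\nu_0$ and $t=t_0$, respectively. Take $\nu_0=pt_0+d_s$ and $\sigma=\nu_0-t_0$. Before the swap, $A_s=\tilde F^*_\infty G\varphi(\tilde F_0^*)^{-1}$, where
\begin{equation}\label{G}
G=\frac1{\eta_s}\mat{\eta_s^2-c_\infty c_0(-q)^\sigma}{c_\infty\zeta^{-p\sigma}}{-c_0\varphi(\zeta)^\sigma}1
=e_-\Big(\frac{G_{21}}{G_{11}}\Big)\mat{G_{11}}00{G_{11}^{-1}}e_+\Big(\frac{G_{12}}{G_{11}}\Big).
\end{equation}

\begin{prop}\label{limit}
Let $n=\frac{r-1-d}2$, let $s\ge0$ lie in $\Sigma$, and let $\eta$ be as in \eqref{alpha}. As $\theta\to0$, $A_s$ tends to a matrix which is holomorphic and invertible on the radii $1/p<R<1$. At $q=p$, a non-zero morphism from this limit to an \'etale $B$ induces a non-zero $G_\infty$-map $V_{k,\cL}\to V(B)$.
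\end{prop}
\begin{proof}
Drop the subscript $s$, and put $X_0=(-1)^np^{-1/2}q^{h/2-b}N!/(n!\,t!\,\nu!)$, evaluated at $\theta=0$. With $t_0=s$, logarithmic differentiation gives, modulo $\theta^2$,
\begin{align*}
\theta\eta_s/X_0&=1+\theta\big(\tfrac{p-1}2\cL+(p+1)H_N-H_t-pH_\nu\big),\\
\theta^2c_\infty c_0(-q)^\sigma/X_0^2&=1+\theta\big((p+1)(2H_N-H_n)-H_a-pH_b-H_t-pH_\nu\big).
\end{align*}
Put $\mathcal H_\infty=H_n+H_b-H_\nu$ and $\mathcal H_0=H_t-H_n-H_a$. In the basis of \eqref{Au}, $G$ therefore tends to
\begin{equation}\label{Glim}
\mat{X_0\big((p-1)\cL+p\mathcal H_\infty-\mathcal H_0\big)}{\frac{q^{h/2}\,a!\,t!}{\sqrt p\,b!\,\nu!}(-q)^{-b}\varphi(z)^{-t}}{*}{0},
\end{equation}
where $*$ is fixed by the determinant $u^{d_s}$.

On the other hand, $V_{k,\cL}|_{G_\infty}$ consists of the pairs $(x,y)$ of crystalline periods with $\varphi x=p^{r/2}x$, $\varphi y=p^{k/2}y$ and $y-x(\cL+\log z)\in\mathrm{Fil}^{k-1}$. At $t=s$ the residues used above give a matrix $P$ whose rows satisfy $x\log z-y=O((z-1)^h)$. Thus $\mathbf x=(x,y-\cL x)P^{-1}$ has no pole at $z=1$, and $\varphi(\mathbf x)=\mathbf xA$, where $A$ is the value at $q=p$ of
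\[
p^{-1/2}q^{h/2}P\mat1{(p-1)\cL}0p\varphi(P)^{-1}.
\]
We may evaluate $F_\infty^*$ and $F_0^*$ by letting $t\to s$ in \eqref{pade}. Up to the monomial factors there, their columns become $(x,y-\mathcal H_\infty x)$ and $(y-\mathcal H_0x,x)$. Indeed, $\mathcal H_\infty$ is the ratio of the coefficients of $z^b$ in the first row, and $\mathcal H_0$ is that of $z^t$ in the second. The extreme coefficients satisfy $x_1/y_1=(-1)^{t+1}N!/(n!t!\nu!)$ and $x_1/x_2=a!t!/(b!\nu!)$. Multiplying out, $(F_\infty^*)^{-1}A\varphi(F_0^*)$ is $u^b$ times \eqref{Glim}. Finally, $\mathbf x\mapsto\mathbf xT$ is non-zero because the period matrix has non-zero determinant.
\end{proof}

For the $q$-adic valuation, Lemma~\ref{nf} applies to every $A_s$. So an invariant $f$ gives series $f_s$ in $q$, whose coefficients are polynomial in $n,\eta_s^{\pm1}$ and rational in $\theta$. The invariant which will measure depth is
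\[
\Delta=d(d+1)\,\beta_d\gamma_{p-1-d}/q\quad(0<d<p-1),\qquad
\Delta=-p\det[\Psi,B_{p-1}]/q^2\quad(d=0,p-1).
\]
If $a_sb_s=0$, then $A_s$ is triangular, so $\Delta_s=0$.

\section{A Cauchy matrix}\label{s6}

Through Section~\ref{s10} we write the formulas for $d\le p-3$. Shifting $s$ by one and inverting $\lambda$ turns $d=p-2,p-1$ into $d=1,0$. A \emph{block} is a pair $\{s,s-1\}$ with $s$ even if $d\le1$, and a singleton otherwise.

A \emph{diagram} is a set $S\subset\Z$ which is bounded below and contains all large integers. Formula \eqref{CS}, with $\Sigma=\Z$ and $\eta_s^{-1}$ for $\alpha_s/\eta$, defines the ratios of the $C_S$. Put $C_m=C_{[m,\infty)}$, so that $C_{m+1}=\eta_mC_m$. A diagram of level $m$ arises from $[m,\infty)$ by some number $e$ of moves $s\to s-2$. The factors $[s,s']$ of equal parity are inverses of twice the hook lengths of two partitions of total size $e$. Hence
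\begin{equation}\label{hook}
C_S/C_m\in(2^ee!)^{-2}\prod_{\rm moves}\rho_s\rho_{s-1}\cdot\Z[\theta].
\end{equation}
Put $\tau=\tau_\od-\lambda\tau_\ev$. For integral $n$, one of the $\rho_s$ vanishes. Only the diagrams containing all $s$ with $n_s<0$ then survive, and we recover sums as in the introduction.

On a finite interval with even maximum, put $W_s=\eta_s^{-1}\prod_{s'>s}[s,s']^2$ and
\[
U_{jl}=\sqrt{W_jW_l}\cdot\begin{cases}\sqrt{-1}/(2\theta+j+l+1),&j\not\equiv l\bmod2,\\ \lambda,&j,l\text{ even},\\0,&j,l\text{ odd}.\end{cases}
\]
For an odd maximum, interchange the parities and invert $\lambda$. Each non-zero minor is a product of two Cauchy determinants, possibly both bordered by ones. So, up to a root of unity, it is $\sqrt{C_SC_{S'}}$ or $\lambda\sqrt{C_SC_{S'}}$. In particular, $\det(1-U)$ is the truncation of $\tau$. The $(j,l)$ entry of the adjugate of $1-U$ is a sum of such terms, with $S=S'$ if $j=l$, and with symmetric difference $\{j,l\}$ otherwise. Their ratios do not depend on the interval, so by \eqref{hook} we may let it tend to $\Z$.

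Fix $\eta_s$ and reduce $\tau/C_s$ modulo $q$. We get $\eta_s-\lambda$ for even $s$ and $1-\lambda\eta_s$ for odd $s$. If $d=0$ there is a third term, and for even $s$ we get $\eta_s+\eta_{s-1}^{-1}-\lambda$. Expanding in $q$ and $\lambda^{-1}$, we find one root of $\tau$ at which $\eta_s^{(-1)^s}$ has leading term $\lambda$. Call it the \emph{$s$-th sheet}. On this sheet, set
\[
\Pi_s=g\,\frac{\mathrm{adj}(1-U)}{\eta\,\partial\tau/\partial\eta}\,g^{-1},\qquad g=\diag(g_j),\quad
\frac{g_{j-1}^2}{g_j^2}=\frac{(-N_j)_{d_j+1}}{(n_j+1)_{d_j+1}}.
\]

\begin{lemma}\label{proj}
The $\Pi_s$ are orthogonal idempotents of trace one. The order of $(\Pi_s)_{jl}$ in $q$ tends to infinity with $|j-s|+|l-s|$. Its coefficients are polynomial in $n$ and meromorphic on $|\theta|\le1$, with poles only at integers. They are divisible by $\prod_{j<m\le l}(-N_m)_{d_m+1}$ if $j<l$, and by $\prod_{l<m\le j}(n_m+1)_{d_m+1}$ if $j>l$.
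\end{lemma}
\begin{proof}
The $\Pi_s$ are conjugate to the spectral projectors of the symmetric matrix $\eta U$. So $\Pi_{jl}\Pi_{lj}=\Pi_{jj}\Pi_{ll}$. On a sheet, $\mathrm{adj}_{jj}=\sum_{S\not\ni j}=-\sum_{S\ni j}$, where the terms of $\tau$ are being summed. The decay now follows from \eqref{hook}.

The denominator of $\rho_m$ is $t_m^2$ times the square of a unit on the disc. Hence $C_SC_{S'}g_j^2/(C_sg_l)^2$ is a square. It is the product of a polynomial in $n$ and a ratio of the two coprime squarefree products in the definition of $g_j^2/g_l^2$. Its square root is therefore a polynomial divisible by the numerator of that ratio.
\end{proof}

For an invariant $f$, or any collection $(f_s)$ of series on the sheets of bounded pole order in $q$, put
\[
f(U)=\sum_sf_s\Pi_s.
\]
This is multiplicative in $f$.

\section{Analysis at the Gauss point}\label{s7}

In this section, $n$ and $\theta$ carry the Gauss valuation of the unit bidisc. Let $\mathcal D$ be the domain $v(q)\ge1$, $|v(\lambda)|\le\varepsilon$. For $d=0$, replace the second condition by $v(\lambda)\ge-\varepsilon$. Let $\mathcal D_0$ be this domain with $\varepsilon=0$.

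\begin{prop}\label{gauss}
There is $c>0$ such that the following holds for all sufficiently small $\varepsilon>0$. The sheets of each block form a finite cover of $\mathcal D$, on which all invariants are analytic for $q\ne0$. At each point:
\begin{enumerate}
\item[(a)] In a suitable basis, $v(\Psi)\ge-O(\varepsilon)$ and $v_{1/3}(B-\Psi)\ge c$.
\item[(b)] Modulo $p^c$, we have $\det\Psi=1$, and $\Psi_{11}=\lambda$ if $d\ne0$, or $\mathrm{tr}\,\Psi=\lambda$ if $d=0$. For $d=0$, over $\mathcal D_0$, this holds modulo $p^{1/2}$, and $v(\mathrm{disc}\,B_{p-1})\ge1$.
\end{enumerate}
If $f$ is bounded on these covers, then $f(U)$ is analytic on $\mathcal D$, with entries bounded by $\sup|f|$. On $\mathcal D_0$ we have $\Delta(U)\equiv\diag(a_sb_s)$ if $d\ne1$. If $d=1$, then $\Delta(U)$ is congruent to the block diagonal matrix with blocks
\begin{equation}\label{blk}
\mat{ab}{\kappa a(a-1)}{\kappa b(b+1)}{(a-1)(b+1)},\qquad a=a_s,\ b=b_s,\ \kappa^2=\frac q{p\lambda^2}.
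\end{equation}
\end{prop}
\begin{proof}
We give the estimates for $v(q)=1$ and $\varepsilon=0$. Increasing $v(q)$ improves them relative to the leading terms. They have uniform margins, so they persist for small $\varepsilon$.

We have $v(\rho_s)=d_s-1$, so each move in \eqref{hook} contributes valuation at least $p-3-\frac2{p-1}\ge\frac32$. Thus, up to a unit and modulo $p$, the equation of a block is $\eta_s^{\pm1}=\lambda$ if $d\ge2$. If $d\le1$ it is
\begin{equation}\label{conic}
\eta_s+\eta'=\lambda,\qquad \eta_s\eta'=\rho_s,\qquad\text{where }\eta'=\eta_{s-1}^{-1}.
\end{equation}

Work on radius $1/3$, with $s$ even. Scale the basis so that the first two off-diagonal monomials of $\tilde F_\infty$ have equal valuation. The monomials in the $j$-th terms of the four series of $\tilde F_\infty$ and of $\varphi(\tilde F_0)$ then have valuations
\[
\frac13\mat{2j}{2j+1}{2j+1}{2j},\qquad \frac{(p-3)j}3+\frac13\mat0{p-2-d}{d-1}0.
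\]
The non-unit denominators are $j!$ and the factors $\nu+l$ with $p\mid d+l$, which have valuation $1$. For $j\ge2$ and $p\geq5$,
\begin{equation}\label{ineq}
\tfrac23j-v(j!)-\lfloor j/p\rfloor\ge\tfrac43.
\end{equation}

\emph{Case $d\ge2$.} Modulo valuation $\frac23$, the only non-constant terms are the two off-diagonal terms of $\tilde F_\infty$ with $j=0$. They have valuation $\frac13$. Lemma~\ref{nf} gives (a), (b) and $\Delta\equiv ab$. Odd $s$ is symmetric.

\emph{Case $d=1$.} Use \eqref{G} with $t_0=0$, on the chart $|\eta_s|=1$ of \eqref{conic}. We have
\[
t\equiv b+1-a,\qquad \rho_s\equiv-\frac{q\,a(a-1)b(b+1)}{pt^2},\qquad G_{11}\equiv\lambda,
\]
and both unipotent factors in \eqref{G} are integral. The diagonal coefficients of $z^{-2}$ in $F_\infty^*$ are integral, as they have no pole at $\nu=1$. So, modulo valuation $\frac23$, $\tilde F_\infty^*$ again has only its two terms with $j=0$ besides the identity, and $\varphi(\tilde F_0^*)$ is the identity.

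Change basis by $e_-(G_{21}/G_{11})$. This removes the lower unipotent factor and, to this precision, creates only small terms of positive exponent. Then change basis by $e_+(-\varphi^{-1}(G_{12}/G_{11}))$. This replaces the upper unipotent factor by a term in $w^{-1}$ of valuation $\ge\frac13$. Lemma~\ref{nf} gives (a), (b) and
\[
\Delta\equiv ab\Big(1+\frac{q(a-1)(b+1)}{pt\eta_s\lambda}\Big)\equiv ab-t\eta'/\lambda.
\]
The chart $|\eta'|=1$ is symmetric. The invariants glue by Lemmas~\ref{nf}(2) and~\ref{contig}.

\emph{Case $d=0$.} Use \eqref{G} with $t_0=0$. Now $G$ is constant with trace $\eta_s+\eta'$, and $v(\eta_s)=-\frac12$. Rescale the original basis so that upper right entries gain $\frac12$ and lower left entries lose $\frac12$. Then $G$ is integral.

Before rescaling, the coefficient of $z^{-1}$ in $F_\infty^*$ is integral. That of $z^{-j}$ has valuation at least $-v(j!)-\lfloor j/p\rfloor$ in the first column, and at least one less than this in the second. By \eqref{ineq}, the only non-constant terms of $F_\infty^*$ and $\varphi(F_0^*)$ of valuation below $\frac13$ are lower left terms in $z^{-1}$ and $\varphi(z)$. They have valuation $\ge\frac16$, and their exponents are not opposite. So the contraction in Lemma~\ref{nf} changes the constant term only by valuation $\ge\frac12$. It also gives $v(B_{p-1})\geq\frac12$ and $\Delta\equiv pb^2G_{12}^2\equiv ab$.

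Finally, the contribution of a block to $f(U)$ is the trace of a holomorphic function divided by $\eta\,\partial\tau/\partial\eta$, so it is holomorphic. At the Shilov points of $\mathcal D$, this denominator is as large as the largest term of $\tau$. The bound follows, and the decay argument of Lemma~\ref{proj} gives convergence. Modulo small terms on $\mathcal D_0$, only the diagrams appearing in the equation of the block contribute. This proves the formula for $\Delta(U)$ when $d\neq1$. For $d=1$ we have $\Pi_{ss}\equiv\eta_s/(\eta_s-\eta')$. So $\eta'(U)$ has diagonal $(0,\lambda)$ and determinant $\rho_s$, and its off-diagonal entries have ratio $g_s^2/g_{s-1}^2$. This gives \eqref{blk}.
\end{proof}

\section{Analysis around integral values of $\theta$}\label{s8}

In this section, we prove that the poles of $f(U)$ cancel.

Let $n,\theta_1$ be integers, $\vartheta=\theta-\theta_1$ and $s^*=-1-2\theta_1-s$. At $\vartheta=0$ we have $n_{s^*}=N_s$ and $a_{s^*}=b_s$. The set $\Sigma^0$ of $s$ with $n_s,N_s\ge0$ there is stable under $*$. Write $2M$ for its size; at the base point this agrees with the earlier $M$.

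Fix $s\in\Sigma^0$ with $t_0=\theta_1+s\ge0$, and use the notation of \eqref{G}. Put $X=\vartheta\eta_s$ and $\xi=\eta_s+\eta_{s^*}^{-1}$. Multiplying the ratios \eqref{rho} gives
\begin{equation}\label{match}
\vartheta^2\frac{\eta_s}{\eta_{s^*}}=-\frac{q^\sigma}p\Big(\frac{N_s!}{n_s!\,t_0!\,\nu_0!}\Big)^2=-\vartheta^2c_\infty c_0(-q)^\sigma\pmod{\vartheta q^\sigma}.
\end{equation}
Let
\[
\mathcal R=\mathbb C_p[\xi^{\pm1}][[\vartheta,q]][X]\big/\big(X^2-\vartheta\xi X+\vartheta^2\eta_s/\eta_{s^*}\big).
\]
After inverting $\vartheta$ and completing, its two branches correspond to $s$ and $s^*$.

\begin{lemma}\label{restrue}
The series $f_s$ and $f_{s^*}$ come from a single element of $\mathcal R[1/q]$.
\end{lemma}
\begin{proof}
By \eqref{match}, we may multiply $c_0$ by a unit $1+O(\vartheta)$ so that $G_{11}=\xi$. The matrix $F_0^*$ remains regular. If $\sigma=0$, then $G$ is a constant matrix over $\mathcal R$, and Lemma~\ref{nf}(1) applies.

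Let $\sigma>0$. Give constants the trivial valuation, put $v(q)=1$, and consider the annulus $0<v(X)<\sigma$. On radius $R$, the lower and upper unipotent entries in \eqref{G} have valuations $\pm\big(\sigma\frac{pR-1}{p-1}-v(X)\big)$. This vanishes at some $R\in(1/p,1)$, so Lemma~\ref{nf}(3) applies with radii on either side of it. Each trace of a word is thus analytic and bounded by $1$ on the annulus. That is, it is a power series in $X$, $q^\sigma/X$ and $q$, which means that it lies in $\mathcal R$. Near the two ends, Lemma~\ref{nf}(1) applies directly to $A_s$ and to $A_{s^*}$. Lemmas~\ref{nf}(2) and~\ref{contig} identify the two expansions with $f_s$ and $f_{s^*}$.
\end{proof}

Let $Y$ be a multiple of $\eta$ with $Y^2=-\eta_s\eta_{s^*}$, and let $I=(\vartheta,Y^2-1)$.

\begin{lemma}\label{resmodel}
We have $\tau\in I^M$, and $\mathrm{adj}_{jl}\in I^{M-1}$ for $j,l\in\Sigma^0$. After multiplication by $\vartheta^{-M}Y^M$ and a common power of $q$, both $\tau$ and $\vartheta\,\mathrm{adj}_{jl}$ lie in $\mathcal R[\lambda]$. For generic $\lambda$, the equation $\tau=0$ cuts out a complete intersection of degree two over the $(\vartheta,q)$-plane, consisting of the sheets $s$ and $s^*$.
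\end{lemma}
\begin{proof}
Form $U$ on the set of $j$ with $n_j\geq0$. By \eqref{rho}, for fixed $Y$, the order of $W_j$ in $\vartheta$ is $1$ on $\Sigma^0$ and $0$ elsewhere. At $\vartheta=0$ we have $\rho_j=\rho_{j^*+1}$, and $[j,l]^2[j^*,l]^2=1$ for $l\ne j,j^*$. It follows that $U_{jj^*}^2=Y^{-2}+O(\vartheta)$ for all $j\in\Sigma^0$. Rescale the coordinates outside $\Sigma^0$ by $\sqrt\vartheta$. Then $U$ is regular and block triangular modulo $\vartheta$, and $1-U$ has corank at least $M$ modulo $I$. This gives the first claim.

Put $L=(Y-Y^{-1})/\vartheta$. Then $\vartheta^{-M}I^M\subset\mathbb C_p[[\vartheta]][Y^{\pm1},L]$. The elements of this ring of degree at most $m$ in $Y^{\pm1}$ are spanned by $1$ and the $L^j,YL^{j-1}$ with $1\le j\le m$. Since $(X,\xi)$ is a unit times $q^{\sigma/2}(Y,L)$, they lie in $q^{-m\sigma/2}\mathcal R$. So a series over this ring which is $q$-integral on both branches lies in $\mathcal R$. By \eqref{hook} and symmetry, the lowest terms of $Y^M\tau$ have the same order on both branches, and no term of $Y^M\mathrm{adj}$ has lower order. This gives the second claim.

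Modulo $(\vartheta,q)$, the normalized $\tau$ is a unit times the linear or three-term expression of Section~\ref{s6}, written in $\xi$, up to multiples of $X$ if $\sigma>0$. If $\sigma=0$ it is a unit times $\xi-\lambda$. Its root is simple, so Hensel's lemma eliminates $\xi$.
\end{proof}

\begin{prop}\label{regular}
The coefficients of $f(U)$ are analytic on the closed $(n,\theta)$-bidisc. Hence the bounds and congruences for $f(U)$ in Proposition~\ref{gauss} hold at every point of the bidisc. If $f$ is replaced by $0$ outside a finite set stable under $*$, there is still no pole at $\theta_1$.
\end{prop}
\begin{proof}
Fix an entry and a power of $q$. Take a large integer $n$ such that $\max\{s:n_s\geq0\}$ is even. Then only sheets in $\Sigma^0$ contribute. The sheets $s,s^*$ contribute the trace of
\[
\frac{f\cdot\vartheta\,\mathrm{adj}_{jl}\,g_j/g_l}{\vartheta\eta\,\partial\tau/\partial\eta}.
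\]
The numerator is regular by the two lemmas. Since $\vartheta\eta\,\partial_\eta=(2X-\vartheta\xi)\partial_\xi+\vartheta X\partial_X$, the denominator is the Jacobian of the complete intersection in Lemma~\ref{resmodel}. So the trace is regular. The coefficients are polynomial in $n$, so there is no pole for any $n$. Now apply the maximum principle.
\end{proof}

\section{The reducible points}\label{s9}

We now specialize to the base point. Here $L$ tends to an affine function of $\cL$, for the choice of sign with $Y\to1$. Lemma~\ref{resmodel} shows that $Q_\od,Q_\ev$ exist and have degree at most $M$. The coefficient of $\cL^M$ in $Q_\od-\lambda Q_\ev$ is a non-zero multiple of $\det(1-U')$, where $U'$ is the part of $U$ indexed by $\Sigma\setminus\Sigma^0$.

\begin{lemma}\label{conv}
These coefficients converge for $0<|q|\le|p|$, and $\det(1-U')\ne0$ when $|v(\lambda)|<\frac12$.
\end{lemma}
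\begin{proof}
For $j\in\Sigma\setminus\Sigma^0$, put $t'=-1-j\ge1$ and $\nu'=pt'+p-1-d_j$. At $\theta=0$,
\[
\eta_j^{-1}=\pm(p+1)p^{-1/2}q^{(\nu'-t')/2}\,\frac{n_j!\,(t'+\nu'-n_j)!}{t'!\,\nu'!}.
\]
Also $\eta_jW_j\in\Z_p$, since a product of $m$ consecutive even integers is divisible by $m!$. A Cauchy denominator has valuation at most the larger of the two numbers $\lfloor\log_pt'\rfloor$. So, apart from the factor $\lambda^{\pm1}$, we have $v(U'_{jl})\ge\frac12(e_j+e_l)$, where
\[
e_j=\tfrac12(\nu'-t'-1)-\lfloor\log_p(t'+\nu')\rfloor-2\lfloor\log_pt'\rfloor\ge\tfrac12.
\]
This grows linearly. Each Taylor coefficient in $\theta$, and each entry joining $j$ to $\Sigma^0$, loses only $O(\log t')$.
\end{proof}

\begin{prop}\label{red}
Let $(p,\lambda)\in\mathcal D$, and let $\cL$ be a root of $Q_\od-\lambda Q_\ev$ at $q=p$, with index $i_s$. Then there is a non-zero morphism from $A_s$ to a normal form $B$ satisfying (a) and (b). Its invariants are the eigenvalues of the $f(U)$ on a common eigenvector supported on $\Sigma^0$.
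\end{prop}
\begin{proof}
By the divisibilities in Lemma~\ref{proj}, the span of $\Sigma^0$ is stable under every $f(U)$. It is also stable under $\sum_{s\in\Sigma^0}\Pi_s$. This idempotent is regular at $\theta=0$, has trace $2M$, and is the identity on that span modulo $q$. So its image is that span, and
\begin{equation}\label{trace}
\mathrm{tr}\big(f(U)\,|\,\Sigma^0\big)=\sum_{s\in\Sigma^0}f_s.
\end{equation}
At $\theta=0$, a pair $s,s^*$ contributes the values of $f$ on the two branches $X=\pm X_0$ of $\mathcal R/\vartheta$. The first is $A_s$ at $\cL=\cL_s(q)$. The second is obtained by changing the signs of $A_s$ and $\lambda$. For $p$-adically small $q$ these series converge to the invariants of actual normal forms. Indeed, the argument of Lemma~\ref{restrue} applies to the rational matrices of Proposition~\ref{limit}.

Apply \eqref{trace} to the powers of $f$. Its value on the branch $\cL_s(q)$ is then an eigenvalue of an analytic matrix of size $2M$, bounded by $\sup|f|$. Fix $\lambda$, with the conventions in the definition of the index. By the primitive element theorem, $\cL_s(q)$ and all the invariants generate a finite extension of the function field of the $q$-disc. Let $\mathcal Z_s$ be the corresponding smooth connected finite cover. It has a point over $(p,\cL)$, and the traces of words obey on it the bounds implied by (a) and (b).

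After a further finite cover, these traces belong to a semisimple family of matrices $\Psi,B_j$ over the function field. Either this family is diagonal, or each $B_j$ is recovered from its traces against four fixed words. Near any point we may choose a stable lattice over the local ring. This makes $B$ an analytic family, convergent on radius $1/4$.

For small $q$, the actual normal form maps non-trivially to its semi-simplification $B$. By Lemma~\ref{closed}, a non-zero morphism $A_s\to B$ exists at every point of $\mathcal Z_s$ with $q\ne0$ and $\cL\neq\infty$. At the given point, the bounds on the traces of words provide a basis in which (a) holds.
\end{proof}

If $(p,\lambda)\in\mathcal D_0$, a change of basis of size $O(\varepsilon)$ makes $\Psi$ integral and keeps the $B_j$ small. Proposition~\ref{limit} gives a non-zero map $V_{k,\cL}\to V(B)$, and the residual determinants agree. Semisimple mod $p$ representations are determined by their restrictions to $G_\infty$. So $\br V_{k,\cL}$ is the reducible representation in Theorem~\ref{main}(1) with parameter $\lambda$.

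A common root of $Q_\od$ and $Q_\ev$ would give this for every unit $\lambda$, which is absurd. Hence $\Lambda_d$ has degree $M$, and the first case of Theorem~\ref{main}(1) is proved.

Suppose moreover that $\br V_{k,\cL}$ is not a twist of $1\oplus\omega$. As in Lemma~\ref{tree}, $G_\infty$ and $G_{\Q_p}$ have the same stable lattices. So $V_{k,\cL}|_{G_\infty}$ is irreducible and isomorphic to $V(B)$. By that lemma, its depth is $v(\beta_d\gamma_{p-1-d})$ or $v(\det[\Psi,B_{p-1}])$. In both cases
\begin{equation}\label{depth}
\text{depth of }V_{k,\cL}=1+v(\Delta).
\end{equation}

\section{The depth}\label{s10}

In this section, we prove that $|\Delta|$ is constant on $\mathcal Z_s$.

\begin{lemma}\label{line}
On each of the lines $a_s=0$ and $b_s=0$, the coefficients of $\Pi_s$ have no pole with $|\theta|\le1$.
\end{lemma}
\begin{proof}
At an integer $\theta_1$ on either line, $n$ is an integer. There $n_s<0\le N_s$ if $t_s\ge0$, and $N_s<0\le n_s$ if $t_s<0$. By \eqref{rho}, the order of $\eta_s/\eta_j$ along the line is
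\[
o_j=1_{n_j\ge0}+1_{N_j<0}-2\cdot1_{t_j<0}.
\]
We have $o_{j^*}=-o_j$, and $o_j\in\{0,1\}$ for $j>j^*$. Such a pair contributes to the order of $C_S$ as follows: $0$ if both or neither lie in $S$, $o_j$ if only $j$ does, and $2-o_j$ if only $j^*$ does. For $[s,\infty)$ and $[s+1,\infty)$ all contributions vanish. Hence every $C_S/C_s$ is regular. Finally, $g_j^2/g_l^2$ has at most a simple pole, and its product with $C_SC_{S'}/C_s^2$ is a square.
\end{proof}

\begin{prop}\label{rows}
There are matrices $E',E''$, analytic and bounded by $1$ on the bidisc times $\mathcal D_0$, such that
\[
E'\Delta(U)=\diag(a_sb_s)E''.
\]
If $d\ne1$, then $E'\equiv E''\equiv1$. If $d=1$, they are block diagonal modulo small terms, with
\[
E'\equiv\mat1{-\kappa a}{-\kappa(b+1)}1,\qquad E''\equiv\mat1\kappa\kappa1E'.
\]
\end{prop}
\begin{proof}
On the two lines $a_sb_s=0$, let $e$ be the $s$-th row of $\Pi_s$. For $d=0$ use instead the sum of the two projectors of the block, whose sheets have the same $a$ and $b$. By Lemma~\ref{line}, $e$ is regular. Since $\Delta_s=0$ there, $e\Delta(U)=0$.

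The lines meet at $t_s=-d_s/(p-1)$. This is not an integer if $d\ne0$. If $d=0$, the block is stable under $*$ there. In either case the projector used is regular in two variables at that point, so the two restrictions agree.

For $d\neq1$, Section~\ref{s7} shows that $e$ is congruent to a coordinate row. For $d=1$, $\rho_s$ is small on the lines attached to either member of the block. The sheets are then separated on all of $\mathcal D_0$. So $e$ is analytic and bounded by $1$, is supported on the block modulo small terms, and has diagonal entry $\equiv1$.

Use $(a_s,b_s)$ as coordinates on the bidisc, and take $e(a_s,0)+e(0,b_s)-e(0,0)$ as the $s$-th row of $E'$. Its product with $\Delta(U)$ vanishes on both lines. Division by $a_sb_s$ preserves the Gauss norm and defines $E''$. The congruences for $d=1$ follow by solving $e\Delta(U)\equiv0$ with \eqref{blk} and multiplying.
\end{proof}

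Consider a point of $\mathcal Z_s$, with $(q,\lambda)\in\mathcal D_0$. The value $\Delta$ there is an eigenvalue of $\Delta(U)$. Choose an eigenvector $x$ of norm one supported on $\Sigma^0$. For every $j$,
\begin{equation}\label{eig}
\Delta\cdot(E'x)_j=a_jb_j\,(E''x)_j.
\end{equation}
If $d\ne1$, a unit coordinate of $x$ gives $|\Delta|=|a_jb_j|$.

Let $d=1$. Then $\kappa^2\not\equiv1$, by our convention on the $q$-disc. Take a block on which $x\not\equiv0$. If $E'x\equiv0$ on it, then \eqref{blk} gives $\Delta\equiv\kappa^{-2}-1$, a unit. Otherwise, since $\kappa^2\not\equiv1$, some coordinate is a unit in both $E'x$ and $E''x$. Again $|\Delta|=|a_jb_j|$.

So $|\Delta|$ takes finitely many values on the connected curve $\mathcal Z_s$, and is constant. We evaluate it on the branch $\cL_s(q)$ at $q=0$. For $d\ne0$, the value of $\Delta$ is $a_sb_s\,d(d+1)/(\nu_s(\nu_s+1))$. For $d=0$, we may take $x$ supported on the blocks of $s$ and $s^*$ in \eqref{eig}. In both cases
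\begin{equation}\label{val}
v(\Delta)=v(a_sb_s)=v\big(i_s(k-1-i_s)\big).
\end{equation}

\section{Proof of the main theorem}\label{s11}

Equations \eqref{depth} and \eqref{val} give the depth in (2). The description of the reductions along the segment is then Ribet's lemma \cite{Rib}.

For (3), let $D$ be the depth. For two matrices, $2\delta$ is the least valuation of an entry of the Gram matrix of their trace-free parts, and $D$ is the valuation of its determinant. By Lemma~\ref{tree},
\[
2\delta=\min\big(v(\mathrm{disc}\,\Psi),\ v(\mathrm{disc}\,B_{p-1}),\ D/2\big).
\]
Now (3) follows from (b). If $D=1$, then $2\delta\le\frac12$, so $\delta$ and $\ell$ are determined.

It remains to prove the second case of (1). We proceed in three steps.

\medskip\noindent\emph{Step 1: outside the $\Omega_d$, only finitely many reductions occur.}
Fix $0\le d\le p-1$ of the parity of $r-1$, and $\bar\lambda\ne\pm1$. Write $M_d$ for $M$; it is $0$ if $d$ is not admissible. Let $\bar\rho$ be a non-split extension of the two characters in (1), ordered so that its unique Serre weight $\sigma_d$ has dimension between $2$ and $p-1$. Every $V_{k,\cL}$ with this semi-simplified reduction is a deformation of $\bar\rho$ \cite{Rib}.

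Let $\mathfrak X$ be the union of the non-crystalline components of the semi-stable deformation space of our weight and determinant. Its points are twists $V_{k,\cL}\otimes\mu_{\pm1}$, and $\cL$ is an analytic map to $\mathbb P^1$ \cite[\S7]{Roz}. Let $x$ be the eigenvalue lifting $\bar\lambda$ of a Frobenius element of $G_\infty\cap\ker\omega$.

By \cite[Theorem 1.1]{Pas}, the special fibres of the semi-stable and crystalline deformation rings have cycles $\sum_\sigma m_\sigma z(\sigma,\bar\rho)$. Here $m_\sigma$ is the multiplicity of $\sigma$ in $\mathrm{St}\otimes\mathrm{Sym}^r$ and in $\mathrm{Sym}^r$, respectively. The only non-zero cycle $z(\sigma,\bar\rho)$ is the smooth curve of ordinary deformations of weight $\sigma_d$, with parameter $x$. So $x$ is finite on $\mathfrak X$, of degree the multiplicity $m_d$ of $\sigma_d$ in $(\mathrm{St}-1)\otimes\mathrm{Sym}^r$.

Suppose $0<d<p-1$; otherwise use $x+x^{-1}$ and $\Lambda_d^{\pm1}$ below. By Section~\ref{s9}, the function $\pm\Lambda_d$ on $\mathfrak X$ omits all unit residue classes but that of $\bar\lambda$. So a component on which it meets this class maps into it. On such components $\pm\Lambda_d=x$ modulo a fixed positive power of $p$. A general value is taken at $2M_d$ points, counting both signs. By Rouch\'e's theorem $m_d\ge2M_d$, with equality only if there are no other components.

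Brauer characters give
\[
(\mathrm{St}-1)\otimes\mathrm{Sym}^r=\sum_{n=0}^r\Theta\big(\omega_2^{n+p(r-n)}\big).
\]
The summand is $\mathrm{St}-1$ if $p+1\mid r-2n$, and then it contains no $\sigma_d$. Otherwise it is the reduction of a cuspidal representation, whose constituents belong to a single $d$. It then contributes at most one to $\sum m_d$. But these $n$ are exactly the $n_s$ with $s\in\Sigma^0$, as $d$ varies. Hence $\sum m_d\le\sum2M_d$, and equality holds throughout. So off the $\Omega_d$ the reduction is irreducible or has $\bar\lambda=\pm1$.

\medskip\noindent\emph{Step 2: the reduction next to $\Omega_d$.}
Put $J_d=\ind(\omega_2^d)\otimes\omega^{(r+1-d)/2}$. At $q=p$, the common eigenvalues of the $f(U)$ on $\Sigma^0$ are analytic on a finite cover of the annulus $|v(\lambda)|\le\varepsilon$. If $d=0$ or $p-1$, diagonalize $\Psi$ on a further cover, and use $p-1$ for both subscripts $d$ and $p-1-d$ below.

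On almost all unit residue classes, Lemma~\ref{tree} shows that $\beta_d\gamma_{p-1-d}$ is strictly larger than every other $\beta_j\gamma_l$. By (a), only finitely many products compete with it. So the strict inequalities persist, uniformly, for $|v(\lambda)|$ close to $0$. Scale so that $\beta_d=1$ and apply Lemma~\ref{edge}, or do the same after swapping the basis. Propositions~\ref{limit} and~\ref{red} show that, just outside $\Omega_d$, the reduction is $J_d$ where $v(\Lambda_d)>0$, and $J_{d+2}$ where $v(\Lambda_d)<0$.

\medskip\noindent\emph{Step 3: constancy.}
The complement of the $\Omega_d$ in $\mathbb P^1$ is a standard subset: it has finitely many connected components, each the complement of finitely many disjoint closed discs. By \cite[\S\S5, 7]{Roz}, the locus with a given irreducible reduction is also standard. Let $\mathcal V$ be a component of the former set. By Step 2 it contains a component $\mathcal V'$ of the locus of some $J_d$.

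Suppose that $\mathcal V'\ne\mathcal V$. Then some closed disc $\mathcal B$ in the complement of $\mathcal V'$ has almost all its residue discs in $\mathcal V$. By Step 1, these are covered by the images of finitely many normalized components of framed semi-stable deformation spaces. Each of them is connected and avoids $\mathcal V'$, so it maps into $\mathcal B$. But a function bounded by $1$ on such a space lies in its complete local ring \cite[7.4.1]{dJ}, and so has constant reduction. Each image therefore meets only one residue disc, a contradiction. So the reduction is constant on $\mathcal V$.

Order the possible types as $\dots<J_d<\Omega_d<J_{d+2}<\Omega_{d+2}<\dots$. By Steps 2 and 3, adjacent pieces of $\mathbb P^1$ have adjacent types. A component of $\{v(\Lambda_d)>0\}$ outside $\Omega_d$ has type $J_d$ at its boundary, so all its types are at most $J_d$. Likewise, all types on a component of $\{v(\Lambda_d)<0\}$ outside $\Omega_d$ are at least $J_{d+2}$. This is the rule in the second case of (1), and Theorem~\ref{main} is proved. \qed

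\end{document}
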